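\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=.8in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{\bf Matching Inhomogeneous Random Graphs at\\ Constant Correlation via SDP Relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}
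\maketitle

\begin{abstract}
Graph matching asks for the hidden vertex correspondence between two correlated graphs. When the edge probabilities are inhomogeneous and unknown, the best polynomial-time guarantee, due to Ding, Fei and Wang, needs correlation $1-O(\log^{-2}n)$ and expected degrees $\Omega(\log^2n)$. They left open whether constant correlation suffices. We give two positive answers. First, a single semidefinite program (SDP) returns the hidden permutation at a constant noise level once the expected degrees are $\Omega(\log n)$. Our one additional assumption is that each vertex sends only a small fraction of its edges to vertices of much larger degree, which holds for comparable degrees and for power-law graphs. Second, if the degrees are $n^{\Omega(1)}$ and every edge probability is at most a constant times the minimum degree divided by $n$, then exact recovery takes polynomial time at \emph{every} positive constant correlation. This includes all unknown probability matrices with entries bounded away from $0$ and $1$. The proofs adapt Ling's dual certificate for the quadratic assignment problem and never estimate the edge probabilities.
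\end{abstract}

\section{Introduction}

Two networks are noisy copies of each other, and the vertex labels of one have been shuffled. Can the labels be restored efficiently when the structure of the network is unknown? The natural estimator for this graph matching problem solves the quadratic assignment problem (QAP)
\begin{equation}\label{qap}
\max_{X\in\mathcal P(n)}\ q_{A,B}(X),\qquad q_{A,B}(X):=\langle AX,XB\rangle=\sum_{i,j,k,l}A_{ik}B_{jl}X_{ij}X_{kl},
\end{equation}
where $A,B$ are the adjacency matrices and $\mathcal P(n)$ is the set of permutation matrices. Since \eqref{qap} is NP-hard, most of the theory concerns random inputs.

For correlated Erd\H os--R\'enyi graphs, degree profiles succeed at correlation $1-O(\log^{-2}n)$ \cite{DMWX}. Mao, Rudelson and Tikhomirov \cite{MRT} reached constant noise, and Mao, Wu, Xu and Yu \cite{MWXY} reached every correlation above the square root of Otter's constant. For polynomially large degrees, Ding and Li \cite{DL} reached every positive constant. Constant correlation has also been achieved for block models with known communities \cite{YSC} or two balanced communities \cite{CR}, and for dense spherical geometric graphs \cite{HJLL}. In all these models, the mean of the adjacency matrix is known or has a structure that can be learned.

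Real networks have hubs, clusters and geometry that are not known in advance. A standard model therefore gives each pair of vertices its own unknown edge probability \cite{LFF,DFW}. The unknown mean can be far larger in norm than the fluctuations that identify the vertices, and it has too many parameters to be estimated. Ding, Fei and Wang \cite{DFW} extended degree profiles to this model. Their algorithm needs correlation $1-O(\log^{-2}n)$ and expected degrees $\Omega(\log^2n)$, and to our knowledge it has the best guarantee to date. They suggest that efficient matching may be possible once the correlation exceeds a certain constant, or even an arbitrary one. The extension to inhomogeneous graphs is also left to future work in \cite{HJLL}. This leads to the question:
\begin{center}
\emph{Can inhomogeneous random graphs be matched in polynomial time at constant correlation?}
\end{center}

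We answer both forms of the question under explicit conditions. Theorem~\ref{thm:one} raises the tolerated noise from $\log^{-2}n$ to a constant and lowers the degree requirement from $\log^2n$ to $\log n$, under a balance condition on the degrees. Theorem~\ref{thm:two} handles every constant correlation for polynomial degrees and edge probabilities of bounded density. It contains the theorem of \cite{DL} and covers the whole dense model of \cite{LFF}. The case of strongly unbalanced degrees, which \cite{DFW} allows, remains open.

Our starting point is Ling's proof \cite{Ling} that an SDP relaxation of the QAP is exact when the noise is small compared with the eigenvalue gaps of $A$. His dual certificate has three ingredients. The squared commutator is positive semidefinite, linear constraints remove its unwanted null directions, and the multipliers of the nonnegativity constraints absorb the first-order noise. We keep this design with two changes. We apply the commutator to the \emph{unknown mean}, which therefore only helps. We also remove the unwanted directions by a constraint built from a weak test on pairs of vertices. No eigenvalue gap then enters the analysis.

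\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, $J$ for the all-ones matrix, and $\circ,\otimes$ for the Hadamard and Kronecker products. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. For symmetric $M,N$, the form $q_{M,N}$ is defined as in \eqref{qap}. It is the quadratic form of $M\otimes N$ when $X$ is read row by row. A \emph{relation} is a subset of $[n]^2$. Its rows and columns are viewed as subsets of $[n]$. ``With high probability'' means with probability $1-o(1)$.

\subsection{Organization}
Section~\ref{s:main} gives the model, the relaxations, the main theorems and examples. Sections~\ref{s:one} and~\ref{s:two} prove the two theorems. The appendix proves a random matrix bound.

\section{Preliminaries and main results}\label{s:main}

Let $A,B$ be symmetric $0$--$1$ matrices with zero diagonal. The pairs $(A_{ik},B_{ik})$, $i<k$, are independent, with
\[
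\E A_{ik}=\E B_{ik}=p_{ik},\qquad \Cov(A_{ik},B_{ik})=c_{ik}\ge0 .
\]
Put $P=(p_{ik})$, $\Gamma=(c_{ik})$, $d_i=\sum_kp_{ik}$, $c_i=\sum_kc_{ik}$ and $d_{\min}=\min_id_i$. We observe $A$ and $\Pi^\top B\Pi$, where the permutation matrix $\Pi$ and the matrices $P,\Gamma$ are all unknown. Our procedures commute with relabeling, so we take $\Pi=I$. Constant correlation means that, for a fixed $\gamma\in(0,1]$,
\begin{equation}\label{A}
c_i\ge\gamma d_i\qquad\text{for all }i.
\end{equation}
Throughout, $\eps:=\gamma/300$. We call the degrees \emph{$\kappa$-balanced} if
\begin{equation}\label{B}
\sum_{i:\,d_i>\kappa d_k}p_{ik}\le\eps d_k\qquad\text{for all }k.
\end{equation}
This always holds when $\max_id_i\le\kappa d_{\min}$.

\subsection{Convex relaxation}

A \emph{pseudo-permutation} is a linear functional $\tE$ on the polynomials of degree at most two in the entries of $X$ such that, for all indices and all affine functions $\ell$,
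\begin{equation}\label{pp}
\begin{aligned}
&\tE1=1,\qquad \tE\ell^2\ge0,\qquad \tE X_{ij}X_{kl}\ge0,\\
&\tE X_{ij}X_{il}=\tE X_{ji}X_{li}=0\quad(j\ne l),\\
&\textstyle \tE\big[\ell\cdot(\sum_jX_{ij}-1)\big]=\tE\big[\ell\cdot(\sum_jX_{ji}-1)\big]=0 .
\end{aligned}
\end{equation}
These are semidefinite constraints on a moment matrix of order $n^2+1$. They give the standard lifted relaxation of the QAP \cite{ZKRW,Ling}.

Let $E$ be a relation of \emph{candidate} matches, and put $z_i=\sum_{j:(i,j)\notin E}X_{ij}$. At constant noise, a simple test will reject some true matches, so we cannot require $z=0$. We impose a budget on $z$ and multiply it by the variables, as in \cite{SA}. Given a nonnegative matrix $\Omega$ and $b>0$, the program is
\begin{equation}\label{sdp}
\max\ \tE\,q_{A,B}(X)\quad\text{s.t.}\quad\eqref{pp},\qquad \tE\Big[X_{kl}\sum_i\Omega_{ki}(b-z_i)\Big]\ge0\quad\text{for all }k,l.
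\end{equation}
It is \emph{exact} if evaluation at $\Pi$ is its unique maximizer.

\paragraph{Convex relaxation I.} Take $\Omega=A$, $b=\eps$ and, for a parameter $\tau>0$,
\begin{equation}\label{Etau}
E=\big\{(i,j):\ |\deg_A(i)-\deg_B(j)|\le\tau\sqrt{\deg_A(i)}\big\}.
\end{equation}

\paragraph{Convex relaxation II.} Take $\Omega=J$ and a small constant $b$. The relation $E$ compares walk counts to a constant number of guessed pairs of vertices. It is defined in Section~\ref{s:two}.

\subsection{Main theorems}

\begin{theorem}\label{thm:one}
For every $\gamma\in(0,1]$ and $\kappa\ge1$ there are constants $\eta,\tau,C_0>0$ with the following property. Assume \eqref{A}, \eqref{B} and
\[
d_i\ge C_0\log n,\qquad \sum_k\PP(A_{ik}\ne B_{ik})\le\eta d_i\qquad\text{for all }i.
\]
Then relaxation I is exact with probability $1-O(1/n)$. In particular, $\Pi$ is recovered in polynomial time.
\end{theorem}

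Nothing is assumed about connectivity, expansion, short cycles or the rank of $P$. The order $\log n$ is optimal, since Erd\H os--R\'enyi graphs of degree $\frac12\log n$ have many isolated vertices.

\begin{theorem}\label{thm:two}
Fix $\beta,\gamma\in(0,1]$ and $\kappa\ge1$. Assume \eqref{A}, and suppose that for some integer $d\ge n^\beta$,
\[
d_i\ge d,\qquad p_{ik}\le\kappa d/n\qquad\text{for all }i,k.
\]
There is a deterministic algorithm, depending only on $\beta,\gamma,\kappa$, that runs in polynomial time and outputs $\Pi$ with high probability.
\end{theorem}

Here $\gamma$ may be arbitrarily small. Polynomial degrees are believed to be necessary for this even in the Erd\H os--R\'enyi case \cite{DDL}.

\subsection{Examples}

\paragraph{Example: the model of Ding, Fei and Wang.}
In \cite{DFW} one has $p_{ik}\le1-\alpha$ and $\PP(A_{ik}=1,B_{ik}=0)\le\sigma p_{ik}$, where $\sigma$ is the noise level. Then $c_{ik}\ge(\alpha-\sigma)p_{ik}$, so \eqref{A} holds with $\gamma=\alpha/2$ when $\sigma\le\alpha/2$. For $\kappa$-balanced degrees, Theorem~\ref{thm:one} applies whenever $\sigma$ is below a constant depending on $\alpha$ and $\kappa$. This covers block models with comparable degrees and any number of unknown communities. It also covers Chung--Lu graphs with power-law exponent $a>2$, where the left side of \eqref{B} is $O(\kappa^{2-a}d_k)$.

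\paragraph{Example: correlated Bernoulli graphs.}
In \cite{LFF}, the $p_{ik}\in[\alpha,1-\alpha]$ are arbitrary and corresponding edges have correlation $\rho$. Theorem~\ref{thm:two} applies with $\gamma=\rho\alpha$ and $\kappa=2/\alpha$. So this model is solved in polynomial time for all fixed $\alpha,\rho>0$.

\paragraph{Example: smoothed worst-case graphs.}
Take any graph of maximum degree at most $d$, where $C\log n\le d\le n/2$, and add the edges of $G(n,d/n)$. Obtain $A$ and $B$ by keeping each edge independently with probability $s$. For large $n$, \eqref{A} and \eqref{B} hold with $\gamma=s/10$ and $\kappa=3$. Hence relaxation I is exact with high probability for $s\ge1-c$, where $c,C>0$ are absolute constants.

\medskip
We close with the limitations. Condition \eqref{B} is not needed in \cite{DFW}. It fails, for instance, for biregular $P$ whose two sides have sizes of different orders, and we prove nothing in that case. Our constants are not optimized, and our algorithms are much slower than the cubic-time algorithm of \cite{DFW}.

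\section{Proof of Theorem~\ref{thm:one}}\label{s:one}

We first prove a sufficient condition for exactness that holds at any constant correlation. It serves both theorems. In this section we assume \eqref{A}, \eqref{B} and $d_{\min}\ge C_0\log n$, with $C_0=C_0(\gamma,\kappa)$ large. Put
\[
W=A-P,\qquad W'=B-P,\qquad D=\diag(d_i),\qquad \delta=\Big(\frac{\eps^2}{2000\kappa}\Big)^2 .
\]

\subsection{Optimality condition of \eqref{sdp}}

Let $Y=X-I$ and $y_i=1-X_{ii}$. Let $\bar Y$ have diagonal entries $y_i$ and off-diagonal entries $X_{ij}$, so that $Y_{ij}=\pm\bar Y_{ij}$. We measure the distance of a pseudo-permutation from the truth by
\[
\cD=\sum_id_i\,\tE y_i .
\]
By \eqref{pp}, under $\tE$ we may replace $y_i$ by $\sum_{j\ne i}X_{ij}$ or by $\sum_{j\ne i}X_{ji}$. In this sense, row $i$ and column $i$ of $\bar Y$ both sum to $2y_i$.

\begin{lemma}\label{lem:pp}
Every pseudo-permutation has the following properties.
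\begin{enumerate}
\item[(i)] $\tE\bar Y_{ij}\bar Y_{kl}\ge0$, $\tE\bar Y_{ij}^2=\tE\bar Y_{ij}$ and $\tE y_iy_k\le\tE y_k$.
\item[(ii)] $\sum_{i,j}\sqrt{d_id_j}\,\tE\bar Y_{ij}^2\le2\cD$.
\item[(iii)] If each $u_i$ is the sum of some of the $X_{ij}$ with $j\ne i$, then $|\tE\,u^\top Ny|\le\|D^{-1/2}ND^{-1/2}\|\,\cD$ for every matrix $N$.
\item[(iv)] $\tE q_{P,P}(X)\le q_{P,P}(I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim of (i) is entrywise nonnegativity. Distinct entries of a row are orthogonal and the row sums to one, which gives the second. The third is $\tE X_{ii}y_k\ge0$. Part (ii) follows from (i) and $2\sqrt{d_id_j}\le d_i+d_j$. For (iii), note that $\tE u_i^2\le\tE y_i^2=\tE y_i$ and that $\|M\|(\|a\|^2+\|a'\|^2)\pm2a^\top Ma'$ is a sum of squares. Apply this with $a=D^{1/2}u$ and $a'=D^{1/2}y$. Finally, $\tE XX^\top=\tE X^\top X=I$, so
\[
0\le\tE\|PX-XP\|_F^2=2q_{P,P}(I)-2\tE q_{P,P}(X).\qedhere
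\]
\end{proof}

\begin{lemma}\label{lem:good}
With probability $1-O(1/n)$, for all $i,j,k$ and $G\in\{A,B\}$,
\begin{gather}
|(AB-P^2)_{ij}-c_i1_{i=j}|\le\eps d_i,\label{g1}\\
|\deg_G(k)-d_k|\le\eps d_k,\qquad \sum_{i:\,d_i>\kappa d_k}G_{ik}\le2\eps d_k,\label{g2}\\
\|D^{-1/2}(G-P)D^{-1/2}\|\le\eps.\label{g3}
\end{gather}
\end{lemma}
\begin{proof}
The entry $(AB)_{ij}$ is a sum of independent indicators with mean $(P^2)_{ij}+c_i1_{i=j}\le d_i$. So \eqref{g1} and \eqref{g2} follow from Bernstein's inequality and a union bound. The matrix in \eqref{g3} is a sum of independent centered matrices, one for each pair. Their norms and the matrix variance are at most $1/d_{\min}$. The matrix Bernstein inequality \cite[Theorem 5.4.1]{V} bounds the failure probability by $2n\exp(-c\eps^2d_{\min})$.
\end{proof}

We need three definitions.
\begin{itemize}
\item A set $F\subseteq[n]$ is \emph{$t$-light} if $\sum_{i\in F}p_{ik}\le td_k$ for all $k$.
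\item A relation is \emph{thin} if all its rows and columns are $\delta$-light.
\item A random set $U\subseteq[n]$ and a random relation $R$ form a \emph{decoupled pair} if, given $(U,R)$, the variables $(A_{ik},B_{ik})$ with $i,k\notin U$ have their original joint law.
\end{itemize}

\begin{theorem}\label{thm:suff}
Let $(U,R)$ be a decoupled pair. With probability $1-O(1/n)$, the following holds for all sets $F$ and relations $E$. Suppose that $R$ is thin, that $F\supseteq U$ is $\eps$-light, and that every $(i,j)\in E$ with $i\ne j$ and $i,j\notin F$ lies in $R$. Put $u_i=\sum_{j\ne i:(i,j)\notin E}X_{ij}$. Then every pseudo-permutation with
\begin{equation}\label{budget}
\tE\,u^\top Py\le3\eps\cD
\end{equation}
satisfies
\begin{equation}\label{growth}
\tE q_{A,B}(X)\le q_{A,B}(I)-\frac\gamma2\,\cD .
\end{equation}
\end{theorem}

If $\cD=0$, then $\tE\|X-I\|_F^2=0$, and Cauchy--Schwarz shows that $\tE$ is evaluation at $I$. So \eqref{sdp} is exact if $I$ is feasible and \eqref{growth} holds on the feasible set.

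Our derivation of \eqref{growth} only adds multiples of the constraints of \eqref{sdp}, with coefficients of size $n^{O(1)}$. These multipliers are the dual certificate. In particular, \eqref{growth} holds up to $n^{O(1)}2^{-n}$ for functionals with moments in $[-2,2]$ that violate the constraints by at most $2^{-n}$. The ellipsoid method finds such a functional with value at least the optimum minus $2^{-n}$ in polynomial time. Rounding the entries of $\tE X$ then gives $\Pi$.

\subsection{Construction of a dual certificate}

Condition on $(U,R)$ with $R$ thin, and add the diagonal to $R$. Since $\delta d_{\min}\ge1$, its rows and columns are now $2\delta$-light. Let $\cQ$ be the coordinate projection onto the matrices supported on $R$.

Let $\cG$ be the set of pairs $\{i,k\}$ outside $U$ with $d_i/d_k\in[1/\kappa,\kappa]$. For a symmetric matrix $N$, let $N^\circ$ keep only the entries in $\cG$, and put $\hat N=D^{-1/4}N^\circ D^{-1/4}$. Write $\hat W=\sum_{e\in\cG}\hat W_e$, where $\hat W_e$ keeps the two entries of the pair $e$, and likewise for $\hat W'$. Finally, split
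\[
\hat P=P_{\rm lo}+P_{\rm hi},
\]
where $P_{\rm lo}$ is the spectral part with eigenvalues of modulus at most $\Lambda=56\kappa^{3/4}/\eps$.

\begin{proposition}[\bf Spectral bounds on a thin relation]\label{prop:spec}
With conditional probability $1-O(1/n)$,
\begin{equation}\label{s1}
\|\hat W\|,\|\hat W'\|\le14\kappa^{1/4},\qquad \|D^{-1/2}(W\circ W'-\Gamma)^\circ D^{-1/2}\|\le\eps,
\end{equation}
and $\|\cQ T\cQ\|\le\eps$ for each of the three operators
\begin{equation}\label{s2}
T=\hat W\otimes P_{\rm lo},\qquad T=P_{\rm lo}\otimes\hat W',\qquad T=\sum_{e\ne e'}\hat W_e\otimes\hat W'_{e'}.
\end{equation}
\end{proposition}
\begin{proof}
The last bound in \eqref{s1} is proved like \eqref{g3}, since $\E(W_{ik}W'_{ik})^2\le p_{ik}$. Let $m=\lceil\log n\rceil$, so that $d_{\min}\ge9m/\delta$, and write $[N]_m=(\E\|N\|^{2m})^{1/2m}$. Fix $\cJ\subseteq\cG$ and put $\hat W_\cJ=\sum_{e\in\cJ}\hat W_e$. Lemma~\ref{lem:norm} with scalar blocks gives
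\begin{equation}\label{m1}
[\hat W_\cJ]_m\le \exp(1/2)\,(2\kappa^{1/4}+1)\le5\kappa^{1/4}.
\end{equation}
Next fix a symmetric matrix $M$, and let $Q_i$ be the coordinate projection onto row $i$ of $R$. For $\{i,k\}\in\cJ$, block $(i,k)$ of $\cQ(\hat W_\cJ\otimes M)\cQ$ is $W_{ik}(d_id_k)^{-1/4}Q_iMQ_k$. The columns of $R$ are $2\delta$-light, so
\[
\sum_{k:\{i,k\}\in\cJ}\frac{p_{ik}}{\sqrt{d_id_k}}\,Q_k\preceq2\delta\sqrt\kappa\,I .
\]
Thus Lemma~\ref{lem:norm} applies with $\sigma^2=2\delta\sqrt\kappa\|M\|^2$ and $b=\|M\|/\sqrt{d_{\min}}$. It gives
\begin{equation}\label{m2}
[\cQ(\hat W_\cJ\otimes M)\cQ]_m\le11\kappa^{1/4}\sqrt\delta\,\|M\|.
\end{equation}
The same bounds hold for $\hat W'$ and with the two factors exchanged.

For the third operator in \eqref{s2} we use standard decoupling. It equals $4\E_\cJ[\hat W_\cJ\otimes\hat W'_{\cG\setminus\cJ}]$ for a uniformly random $\cJ\subseteq\cG$. For fixed $\cJ$, the two factors are independent. Conditioning on the second and using \eqref{m2} and \eqref{m1} gives $[\cQ T\cQ]_m\le220\sqrt{\kappa\delta}$.

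By Markov's inequality, $\|N\|\le2.72[N]_m$ with probability at least $1-n^{-2}$. It remains to note that $30\kappa^{1/4}\sqrt\delta\Lambda\le\eps$ and $600\sqrt{\kappa\delta}\le\eps$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:suff}]
Work on the events of Lemma~\ref{lem:good} and Proposition~\ref{prop:spec}. The rest of the argument is deterministic. Expanding at $I$ and using Lemma~\ref{lem:pp}(iv),
\begin{equation}\label{expand}
\tE q_{A,B}(X)-q_{A,B}(I)\le2\tE\langle Y,AB-P^2\rangle+\tE\big[q_{A,B}(Y)-q_{P,P}(Y)\big].
\end{equation}

\emph{Step 1: the linear term.} By \eqref{g1},
\begin{equation}\label{lin}
2\tE\langle Y,AB-P^2\rangle\le-2\sum_ic_i\tE y_i+4\eps\cD .
\end{equation}

\emph{Step 2: reduction to $R$ and $\cG$.} Let $Z=\cQ Y$. We claim that
\begin{equation}\label{rem}
\tE\big[q_{A,B}(Y)-q_{P,P}(Y)\big]\le\tE\big[q_{A^\circ,B^\circ}(Z)-q_{P^\circ,P^\circ}(Z)\big]+124\eps\cD .
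\end{equation}
The two brackets differ by a sum of terms $(A_{ik}B_{jl}-p_{ik}p_{jl})Y_{ij}Y_{kl}$. Each nonzero term falls into at least one of three classes:
\begin{enumerate}
\item[(a)] one of $i,k,j,l$ lies in $F$;
\item[(b)] $d_i/d_k$ or $d_j/d_l$ lies outside $[1/\kappa,\kappa]$;
\item[(c)] $(i,j)$ or $(k,l)$ is off the diagonal and outside $E$.
\end{enumerate}
The modulus of the coefficient is at most $(A+P)_{ik}$, and also at most $(B+P)_{jl}$. Moreover, $|\tE Y_{ij}Y_{kl}|=\tE\bar Y_{ij}\bar Y_{kl}$. Summing over $j$ and $l$, the terms with $i\in F$ contribute at most
\[
4\sum_{i\in F}\sum_k(2P+W)_{ik}\tE y_iy_k\le4(2\eps+\eps)\cD,
\]
by lightness, Lemma~\ref{lem:pp}(i),(iii) and \eqref{g3}. The other three indices are symmetric, so class (a) costs $48\eps\cD$. By \eqref{B} and \eqref{g2}, the terms with $d_i>\kappa d_k$ contribute at most
\[
4\sum_k\tE y_k\sum_{i:\,d_i>\kappa d_k}(A+P)_{ik}\le12\eps\cD,
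\]
so class (b) also costs $48\eps\cD$. By \eqref{budget} and \eqref{g3}, class (c) costs at most $4\tE\,u^\top(2P+W)y\le28\eps\cD$. This proves \eqref{rem}.

\emph{Step 3: the quadratic term on $R$.} Put $\hat Z=D^{1/4}ZD^{1/4}$. Then $\tE\|\hat Z\|_F^2\le2\cD$ by Lemma~\ref{lem:pp}(ii), and
\[
q_{A^\circ,B^\circ}(Z)-q_{P^\circ,P^\circ}(Z)=q_{\hat W,\hat P}(\hat Z)+q_{\hat P,\hat W'}(\hat Z)+q_{\hat W,\hat W'}(\hat Z).
\]
The three operators in \eqref{s2} contribute at most $6\eps\cD$ in total. What remains are the terms with $P_{\rm hi}$ and the terms with $e=e'$.

The norm of $P_{\rm hi}$ can be very large, but
\[
\hat W\otimes P_{\rm hi}\preceq\Lambda^{-1}\|\hat W\|\,I\otimes\hat P^2 .
\]
The rows of $\hat P$ have squared norm at most $\sqrt\kappa$, so all entries of $\hat P^2$ lie in $[0,\sqrt\kappa]$. Therefore
\[
\tE q_{I,\hat P^2}(\hat Z)\le\sqrt\kappa\sum_i\tE\Big(\sum_j(d_id_j)^{1/4}\bar Y_{ij}\Big)^2\le2\sqrt\kappa\sum_{i,j}\sqrt{d_id_j}\,\tE\bar Y_{ij}^2\le4\sqrt\kappa\,\cD .
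\]
In the middle step we split off $j=i$ and used the orthogonality of the other entries of the row. By \eqref{s1} and the choice of $\Lambda$, we get $\tE q_{\hat W,P_{\rm hi}}(\hat Z)\le\eps\cD$. Using columns in place of rows gives $\tE q_{P_{\rm hi},\hat W'}(\hat Z)\le\eps\cD$.

The terms with $e=e'$ add up to
\[
\sum_{i,k}(W\circ W')^\circ_{ik}\,(y_iy_k+Z_{ik}Z_{ki}).
\]
Since $c_{ik}\ge0$, Lemma~\ref{lem:pp}(i),(iii) and \eqref{s1} bound the first part by $\sum_ic_i\tE y_i+\eps\cD$. The second part is at most $\sum_{i\ne k}\tE X_{ik}X_{ki}\le\sum_i\tE y_i\le\eps\cD$. Altogether,
\begin{equation}\label{quad}
\tE\big[q_{A^\circ,B^\circ}(Z)-q_{P^\circ,P^\circ}(Z)\big]\le\sum_ic_i\tE y_i+10\eps\cD .
\end{equation}
By \eqref{lin}, \eqref{rem} and \eqref{quad}, the right side of \eqref{expand} is at most $-\sum_ic_i\tE y_i+138\eps\cD$. By \eqref{A}, this is at most $-\gamma\cD/2$.
\end{proof}

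The relation \eqref{Etau} depends on every edge, so it cannot serve as $R$. We reduce the degrees modulo a small multiple of their standard deviation, a device related to the cyclic bins of \cite{DFW}. The edges to a light set $U$ then make the residues almost independent of the rest of the graph.

\begin{proof}[\bf Proof of Theorem~\ref{thm:one}]
Set $\nu=\eps\sqrt{\gamma\eps}/32$, $\tau=\nu\delta/28$ and $\eta=\eps\tau^2/512$. We may assume $\tau\sqrt{d_{\min}}\ge4$. Each event below holds with probability $1-O(1/n)$, and we intersect it with the event of Lemma~\ref{lem:good}.

\emph{Step 1: the truth is feasible.} Let $F_0=\{i:|\deg_A(i)-\deg_B(i)|>\tau\sqrt{d_i}/2\}$. By \eqref{g2}, $(i,i)\in E$ for $i\notin F_0$. Fix $k$, and let $g_i$ be either $A_{ik}1_{F_0}(i)$ or $p_{ik}1_{F_0}(i)$. If $i\in F_0$, then $|\sum_{l\ne k}(A-B)_{il}|>\tau\sqrt{d_i}/4$. This sum is centered, is independent of $A_{ik}$ and has variance at most $\eta d_i$. Hence $\E g_i\le16\eta p_{ik}/\tau^2$.

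Each pair of vertices affects at most two of the $g_i\in[0,1]$. Finner's generalization of H\"older's inequality \cite{Finner} therefore gives
\[
\E\exp\Big(\sum_ig_i\Big)\le\prod_i\big(\E e^{2g_i}\big)^{1/2}\le\exp\Big(4\sum_i\E g_i\Big)\le e^{\eps d_k/8}.
\]
By Markov's inequality and a union bound, $\sum_ig_i\le\eps d_k/4$ for all $k$ and both choices of $g$. So $F_0$ is $\eps/4$-light, and $I$ is feasible for \eqref{sdp}.

\emph{Step 2: masking the degrees.} There is a deterministic $\eps/4$-light set $U$ with
\[
\sum_{k\in U}p_{ik}(1-p_{ik})\ge\gamma\eps d_i/16\qquad\text{for all }i.
\]
Indeed, $p_{ik}(1-p_{ik})\ge c_{ik}$, so by Chernoff's bound it suffices to include each vertex independently with probability $\eps/8$.

For $i\notin U$, let $N_i=\sum_{k\in U}A_{ik}$, and let $m_i$ be the power of two in $(\nu\sqrt{d_i}/2,\nu\sqrt{d_i}]$. A sum of independent indicators is unimodal. If its variance is $\sigma^2$, its atoms are at most $1/\sigma$, because its characteristic function has modulus at most $\exp(-2\sigma^2t^2/\pi^2)$ on $[-\pi,\pi]$. By unimodality, the total variation distance between $N_i$ and $N_i+1$ is the largest atom. Averaging over the shifts $0,\dots,m_i-1$ shows that $N_i\bmod m_i$ is within distance $4\nu/\sqrt{\gamma\eps}=\eps/8$ of uniform.

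Condition on all pairs inside $U^c$. The degrees $\deg_A(i)$, $i\notin U$, are then independent shifts of the $N_i$. With extra randomness, couple each of them independently to a uniform residue $h_i$ modulo $m_i$, with failure probability at most $\eps/8$. The conditional law of $h=(h_i)$ does not depend on the conditioning, so $h$ is independent of the pairs inside $U^c$. By Chernoff's bound, the set $F_1$ where the coupling fails is $\eps/4$-light. Thus $F=U\cup F_0\cup F_1$ is $\eps$-light.

\emph{Step 3: a thin relation.} For distinct $i,j\notin U$, put $(i,j)$ in $R$ if $h_i-h_j$ is congruent modulo $\min(m_i,m_j)$ to an integer of modulus at most $3\tau\sqrt{\min(d_i,d_j)}$. The pair $(U,R)$ is decoupled, and $R$ is symmetric. Given $h_j$, the events $(i,j)\in R$ are independent and have probability at most $14\tau/\nu=\delta/2$. By Chernoff's bound, $R$ is thin.

Let $(i,j)\in E$ with $i\ne j$ and $i,j\notin F$. By \eqref{g2}, $d_i/d_j\in[1/2,2]$ and
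\[
|\deg_A(i)-\deg_A(j)|\le\tau\sqrt{2d_i}+\tau\sqrt{d_j}/2\le3\tau\sqrt{\min(d_i,d_j)}.
\]
Hence $(i,j)\in R$.

\emph{Step 4: the budget.} Sum the last constraint of \eqref{sdp} over all $k$ and $l\ne k$. Since $u_i$ is a partial sum of $z_i$, we get $\tE\,u^\top Ay\le\eps\sum_k\deg_A(k)\tE y_k\le2\eps\cD$. Lemma~\ref{lem:pp}(iii) and \eqref{g3} then give \eqref{budget}. Theorem~\ref{thm:suff} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:two}}\label{s:two}

Put $p=\kappa d/n$, $\zeta=\delta/\kappa$ and $\omega=\zeta^2/20$. Since $d\le d_i\le\kappa d$, condition \eqref{B} holds, and every set of at most $\zeta n$ vertices is $\delta$-light. We use relaxation II with $b=\zeta$. Its budget constraint gives
\[
\tE\,u^\top Py\le p\,\zeta n\sum_k\tE y_k\le\delta\cD,
\]
which implies \eqref{budget}. It remains to construct $E$. As in \cite{DL}, we guess a constant number of true pairs, called seeds. As in \cite{MX,DL}, we then use their large neighborhoods.

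\subsection{The algorithm and its optimality condition}

The value of $d$ will determine bounded integers $r\ge0$ and $K$, and a bounded list of tests. Given ordered $K$-tuples $S,S'$ of distinct vertices, define the signatures
\[
x_i=\big((A^{r+1})_{is}\big)_{s\in S},\qquad x'_j=\big((B^{r+1})_{js}\big)_{s\in S'}.
\]
A test accepts or rejects $(i,j)$ according to $(x_i,x'_j)$. Let $E_0$ be the accepted relation. Obtain $E$ by emptying every row and column of $E_0$ that has more than $\zeta n$ elements. Then $E$ is thin.

The algorithm tries all integers $d\in[n^\beta,n]$, all $S,S'$ and all tests. Each time, it solves relaxation II and rounds $\tE X$. Among the permutation matrices so obtained, it returns one with the largest value of \eqref{qap}. This takes polynomial time. By the next lemma, a version of a result in \cite{LFF}, one exact run suffices. So from now on, $d$ is correct and $S'=S$.

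\begin{lemma}\label{lem:qap}
With high probability, $I$ is the unique maximizer of \eqref{qap}.
\end{lemma}
\begin{proof}
Let a permutation $\pi$ move the set $M\ne\emptyset$, and put $V=\sum_{i\in M}d_i$. Its loss relative to $I$ is twice $\sum_eA_e(B_e-B_{\pi e})$, summed over the pairs with $\pi e\ne e$. By Cauchy--Schwarz, $\sum_ep_ep_{\pi e}\le\sum_ep_e^2$, so the sum has mean at least $\sum_ec_e$. Each $i\in M$ lies in at most one fixed pair, so this is at least $\gamma V/4$.

The variances of the terms add up to at most $V$. Three-coloring the cycles of $\pi$ on pairs splits the terms into three classes, each consisting of independent variables. By Bernstein's inequality, the loss is nonpositive with probability at most $3\exp(-c\gamma^2|M|d)$. At most $n^t$ permutations have $|M|=t$, and a union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lem:test}
Fix $S$ and a test. Let $(U,E)$ be a decoupled pair, and let $\cF$ be a $\sigma$-field that determines $U$ and given which the $(x_i,x_i')$, $i\notin U$, are independent. Let $\mathcal H$ be the event that
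\begin{itemize}
\item $|U|\le\omega n$;
\item given $\cF$, the expected number of rejected $(i,i)$ with $i\notin U$ is at most $\omega n$;
\item given $\cF$, the expected number of accepted $(i,j)$ with distinct $i,j\notin U$ is at most $\omega n^2$.
\end{itemize}
Then the probability that $\mathcal H$ holds and relaxation II is not exact is $O(1/n)$.
\end{lemma}
\begin{proof}
Changing one $(x_i,x_i')$ changes the two counts by at most $1$ and $2n$. On $\mathcal H$, McDiarmid's inequality shows that they are at most $2\omega n$ and $2\omega n^2$, except with exponentially small probability. Then $|E_0|\le5\omega n^2=\zeta^2n^2/4$, so at most $\zeta n/4$ rows and $\zeta n/4$ columns are emptied. Thus $E$ misses at most $3\omega n+\zeta n/2\le\zeta n$ diagonal pairs, and $I$ is feasible. Apply Theorem~\ref{thm:suff} with $R=E$ and $F=U$.
\end{proof}

\subsection{Construction of the test for sparse graphs}

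Here $C$ denotes constants that depend only on $\beta,\gamma,\kappa$. We will choose a large integer $K_0$, and then $\theta>0$ so that $\theta_1=K_0^2\theta$ is small. The symbols $O$ and $o$ may also depend on $K_0$ and $\theta$.

Assume $d<\theta n$. Define $r\in[1,1/\beta]$ by $d^r<\theta n\le d^{r+1}$, and put
\[
\lambda=d^{r+1}/n\in[\theta,d],\qquad K=\lceil K_0/\min(1,\lambda)\rceil,\qquad a=\gamma^{1+1/\beta}/2 .
\]
If $\lambda\ge1$, then $K=K_0$. If $\lambda<1$, then $K$ is bounded and $d^r/n<1/d$. So for large $n$,
\begin{equation}\label{Kfacts}
K\ge K_0,\qquad K\lambda\ge K_0,\qquad K^2d^r/n\le\theta_1 .
\end{equation}
The test accepts $(i,j)$ when
\begin{equation}\label{Ttest}
T_{ij}:=\one^\top(x_i+x'_j)-\|x_i-x'_j\|^2\ge aK\lambda .
\end{equation}
The first term estimates the total variance of the two signatures, so the test needs no knowledge of $P$.

Fix $S$. Let $H$ be the union of the two graphs, and $A\wedge B$ their intersection. Let $U_t$ be the ball of radius $t$ around $S$ in $H$, and let $L_t=U_t\setminus U_{t-1}$, with $U_{-1}=\emptyset$. Let $\cF_t$ reveal all pairs that meet $U_{t-1}$. Given $\cF_t$, the other pairs have their original law. For $s\in S$ and $G\in\{A,B,A\wedge B,H\}$, put
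\[
f_t^{G,s}(k)=(G^t)_{ks}1_{L_t}(k),\qquad w_t=\sum_{s\in S}f^{H,s}_t .
\]
These vectors and $U_t$ are determined by $\cF_t$, and
\begin{equation}\label{rec}
f_{t+1}^{G,s}(k)=(G^{t+1})_{ks}=\sum_{l\in L_t}G_{kl}f_t^{G,s}(l)\qquad(k\notin U_t).
\end{equation}

\begin{lemma}\label{lem:walk}
With probability $1-o(1)$, uniformly in $S$, the following hold for all $s\in S$ and $i\in[n]$.
\begin{enumerate}
\item[(i)] $\|f_t^{H,s}\|_1\le Cd^t$ and $|U_t|\le CKd^t$ for $t\le r$.
\item[(ii)] $w_t\le C$ for $t<r$, and $\sum_{k:\,w_r(k)\ge2}w_r(k)^4\le C\theta_1d^r$.
\item[(iii)] $(Pf_r^{G,s})_i=(P^rG)_{is}+o(\sqrt\lambda)$ for $G\in\{A,B\}$.
\item[(iv)] $(\Gamma f_r^{A\wedge B,s})_i\ge(\Gamma^{r+1})_{is}-o(\lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
With high probability, $H$ has maximum degree at most $3\kappa d$, which gives (i). When we condition on $\cF_t$ below, we assume the bounds already proved up to time $t$. They are $\cF_t$-measurable.

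For $1\le t\le r$ and $k\notin U_{t-1}$, let $N_t(k)$ count the $H$-neighbors of $k$ in $L_{t-1}$. Given $\cF_{t-1}$, these counts are independent, and $\PP(N_t(k)\ge j)\le\alpha_t^j/j!$ with $\alpha_t=CKd^t/n\le1$. For $t<r$ we have $\alpha_t\le n^{-\beta/2}$, so with high probability $N_t\le1+4/\beta$ everywhere. Since $w_t(k)\le N_t(k)\max w_{t-1}$, we get $w_t\le C$ for $t<r$ and $w_r\le CN_r$.

Next, $\E[N_t(k)^81_{N_t(k)\ge2}]\le C\alpha_t^2$, and $n\alpha_t^2\le C\theta_1d^t$ by \eqref{Kfacts}. Chebyshev's inequality gives, with high probability,
\[
\sum_{k:\,N_t(k)\ge2}N_t(k)^4\le C\theta_1d^t\qquad(1\le t\le r).
\]
This bounds the part of the sum in (ii) with $N_r(k)\ge2$. If $w_r(k)\ge2$ and $N_r(k)=1$, then $w_r(k)\le C$, and for some $t<r$ the vertex $k$ is within distance $r-t$ of a vertex with $N_t\ge2$. There are at most $C\theta_1d^r$ such $k$. This proves (ii).

Let $G\in\{A,B,A\wedge B\}$, $\bar G=\E G$ and $f_t=f_t^{G,s}$. Fix $\phi\in[-1,1]^n$ and $t<r$. Given $\cF_t$, \eqref{rec} writes $\langle\phi,f_{t+1}\rangle$ as a sum of independent terms, each bounded by $C$, with total variance at most $Cd^{t+1}$. Its mean differs from $\langle\bar G\phi,f_t\rangle$ by at most $p|U_t|\|f_t\|_1\le CKd^t$. By Bernstein's inequality, except with probability $\exp(-\Omega(\log^2n))$,
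\[
\langle\phi,f_{t+1}\rangle=\langle\bar G\phi,f_t\rangle+O\big(d^{(t+1)/2}\log n+d^t\big).
\]
Iterate this, using $\|\bar G\phi\|_\infty\le\kappa d$, down to $f_1$ or down to $f_0$. Since $f_1$ agrees with column $s$ of $G$ outside $S$, we obtain
\[
\langle\phi,f_r\rangle=(\phi^\top\bar G^{r-1}G)_s+O(d^{r-1}\log n),\qquad \langle\phi,f_r\rangle=(\phi^\top\bar G^r)_s+o(d^r).
\]
The first formula, applied to the rows of $P/p$, gives (iii), because $pd^{r-1}\log n=\kappa\lambda d^{-1}\log n=o(\sqrt\lambda)$. The second, applied to the rows of $\Gamma/p$, gives (iv), because $\E(A\wedge B)\ge\Gamma$ entrywise.
\end{proof}

\begin{proposition}\label{prop:sparse}
For suitable $K_0$ and $\theta$, if $d<\theta n$, then with high probability some $S$ makes relaxation II exact with the test \eqref{Ttest}.
\end{proposition}
\begin{proof}
We apply Lemma~\ref{lem:test} with $U=U_r$ and $\cF=\cF_r$. All signatures are $\cF_{r+1}$-measurable, so $(U,E)$ is decoupled. Put $f(k)=(f_r^{A,s}(k))_{s\in S}$ and $f'(k)=(f_r^{B,s}(k))_{s\in S}$. By \eqref{rec}, for $i\notin U$,
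\[
x_i=\sum_{k\in L_r}A_{ik}f(k),\qquad x_i'=\sum_{k\in L_r}B_{ik}f'(k).
\]
So these pairs are independent given $\cF$. Assume the conclusions of Lemma~\ref{lem:walk}. In particular, $|U|\le C\theta_1n$. All moments of $T_{ij}$ below are conditional on $\cF$.

\emph{Mean and variance.} Fix $i,j\notin U$, and write
\[
x_i-x_j'=\mu+\sum_{k\in L_r}\xi_k,\qquad \xi_k=W_{ik}f(k)-W'_{jk}f'(k),
\]
where $\mu$ is the mean. The $\xi_k$ are independent and centered. If $w_r(k)=1$, then each of $f(k),f'(k)$ is zero or a coordinate vector. Hence
\[
|\E\one^\top x_i-\Tr\Cov(x_i)|\le p^2|L_r|+2p\sum_{k:\,w_r(k)\ge2}w_r(k)^2\le C\theta_1K\lambda,
\]
and similarly for $x_j'$. With $\varrho_i=\sum_kc_{ik}\langle f(k),f'(k)\rangle$, this gives
\begin{equation}\label{Tmean}
\big|\E T_{ij}+\|\mu\|^2-2\varrho_i1_{i=j}\big|\le C\theta_1K\lambda .
\end{equation}

Let $\Sigma=\sum_k\E\xi_k\xi_k^\top\preceq2p\sum_k\big(f(k)f(k)^\top+f'(k)f'(k)^\top\big)$. In the last sum, the vertices with $w_r(k)=1$ give a diagonal matrix with entries at most $Cd^r$, and the others give trace at most $C\theta_1d^r$. So $\|\Sigma\|\le C\lambda$. Also $p\sum_kw_r(k)^4\le CK\lambda$. Therefore
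\begin{gather*}
\Var\Big\|\sum_k\xi_k\Big\|^2\le\sum_k\E\|\xi_k\|^4+2\|\Sigma\|_F^2\le CK\lambda+CK\lambda^2,\\
\Var\Big\langle\mu,\sum_k\xi_k\Big\rangle\le C\lambda\|\mu\|^2,\qquad \Var\big(\one^\top(x_i+x_j')\big)\le CK\lambda .
\end{gather*}
By \eqref{Kfacts}, these bounds imply
\begin{equation}\label{Tvar}
\Var T_{ij}\le\frac C{K_0}\big(K\lambda+\|\mu\|^2\big)^2 .
\end{equation}
Take $K_0$ large and $\theta_1$ small. By \eqref{Tmean}, \eqref{Tvar} and Chebyshev's inequality, a pair with $i\ne j$ is accepted with probability at most $C/K_0$.

\emph{True pairs.} Suppose that $i=j$ satisfies
\begin{equation}\label{typ}
\sum_{s\in S}(\Gamma^{r+1})_{is}\ge aK\lambda,\qquad \sum_{s\in S}\big(P^r(A-B)\big)_{is}^2\le\lambda .
\end{equation}
Then $\|\mu\|^2\le2\lambda$ by Lemma~\ref{lem:walk}(iii). Walk counts are integers, so $f_r^{A,s}f_r^{B,s}\ge f_r^{A\wedge B,s}$ entrywise, and Lemma~\ref{lem:walk}(iv) gives $\varrho_i\ge(a-o(1))K\lambda$. Thus $\E T_{ii}\ge\frac32aK\lambda$, and $(i,i)$ is rejected with probability at most $C/K_0$.

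\emph{Choice of seeds.} By Lemma~\ref{lem:norm}, $\|A-B\|\le C\sqrt d$ with high probability. Fix such graphs, and draw $S$ uniformly. The matrix $\Gamma^{r+1}$ has entries at most $C\lambda$ and row sums at least $(\gamma d)^{r+1}\ge2an\lambda$. By Chebyshev's inequality, each $i$ violates the first part of \eqref{typ} with probability at most $C/K_0$. The entries of $P^r$ are at most $Cd^r/n$, so
\[
\E_S\sum_i\sum_{s\in S}\big(P^r(A-B)\big)_{is}^2\le\frac Kn\|P^r\|_F^2\|A-B\|^2\le C\lambda Kd^r\le C\theta_1\lambda n .
\]
By Markov's inequality, for at least half of all $S$, condition \eqref{typ} fails for at most $C(K_0^{-1}+\theta_1)n$ vertices. Choose $K_0$, and then $\theta$, so that $K_0^{-1}+\theta_1$ is a small enough multiple of $\omega$. For each such $S$, the conclusions of Lemma~\ref{lem:walk} then imply the event $\mathcal H$.

Finally, for each fixed $S$, the exceptional events of Lemmas~\ref{lem:test} and~\ref{lem:walk} have probability $o(1)$. By Markov's inequality, with high probability they occur for fewer than half of all $S$. So some $S$ gives an exact relaxation.
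\end{proof}

\subsection{Construction of the test for dense graphs}

\begin{proof}[\bf Proof of Theorem~\ref{thm:two}]
By Lemma~\ref{lem:qap} and Proposition~\ref{prop:sparse}, it remains to find an exact run when $d\ge\theta n$. Take $r=0$, $a=\gamma\theta/4$ and a large constant $K$. The signatures lie in $\{0,1\}^K$, so there are boundedly many tests, and the algorithm tries all of them. We may therefore choose the seeds and the test using $P$ and $\Gamma$.

For a uniform $S$, the sum $\sum_{s\in S}c_{is}$ has mean at least $4aK$ and variance at most $K$. So we can fix $S$ such that this sum is at least $3aK$ for all but $n/(a^2K)$ vertices $i$. We use Lemma~\ref{lem:test} with $U=S$ and $\cF$ trivial.

Let $\mu_i=(p_{is})_{s\in S}$. Let $G$ project onto the eigenvectors of $n^{-1}\sum_i\mu_i\mu_i^\top$ with eigenvalue at most $\sqrt K$. That matrix has trace at most $K$, so $\Tr(I-G)\le\sqrt K$. The test accepts $(i,j)$ when $x_i^\top Gx_j'\ge aK$.

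For distinct $i,j\notin S$, the vectors $x_i$ and $x_j'$ are independent, and $\E x_ix_i^\top\preceq\mu_i\mu_i^\top+I$. Hence
\[
\sum_{i\notin S\cup\{j\}}\E(x_i^\top Gx_j')^2\le n(\sqrt K+1)K .
\]
So the expected number of accepted false pairs outside $S$ is at most $2n^2/(a^2\sqrt K)$.

Now let $i\notin S$ satisfy $\sum_{s\in S}c_{is}\ge3aK$. Then
\[
\E x_i^\top Gx_i'=\mu_i^\top G\mu_i+\sum_{s\in S}G_{ss}c_{is}\ge3aK-\sqrt K\ge2aK .
\]
Resampling $(A_{is},B_{is})$ changes the statistic by at most $|(Gx_i)_s|+|(Gx_i')_s|+1$. By the Efron--Stein inequality, its variance is at most $5K$. So $(i,i)$ is rejected with probability at most $5/(a^2K)$. For large $K$, the event $\mathcal H$ holds, and Lemma~\ref{lem:test} completes the proof.
\end{proof}

\appendix
\section{Appendix}

For scalar blocks, bounds of the following type are due to Bandeira and van Handel \cite{BvH}. We need matrix blocks, and it is essential that no logarithm multiplies $\sigma$. The proof splits the matrix into creation and annihilation operators, a standard device in free probability.

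\begin{lemma}\label{lem:norm}
For the pairs $e=\{i,k\}$ in $[n]$, let $W_e$ be independent centered Bernoulli variables with parameters $p_e$ and variances $v_e$. Let $C_{ik}=C_{ki}^\top$ be fixed $N\times N$ matrices with
\[
\|C_{ik}\|\le b,\qquad \Big\|\sum_kv_{ik}C_{ik}C_{ik}^\top\Big\|\le\sigma^2 .
\]
Let $\Xi$ have blocks $W_{ik}C_{ik}$ off the diagonal and zero blocks on it. Then, for every integer $m\ge1$,
\[
\big(\E\|\Xi\|^{2m}\big)^{1/2m}\le(nN)^{1/2m}\big(2\sigma+3b\sqrt m\big).
\]
\end{lemma}
\begin{proof}[\bf Proof of Lemma~\ref{lem:norm}]
Discard the pairs with $v_e=0$. The products $\chi_S=\prod_{e\in S}W_e/\sqrt{v_e}$, indexed by graphs $S$ on $[n]$, are orthonormal. Let $\mathcal V_m$ be the space of random vectors $f=(f_i)_{i\le n}$ with $f_i=\sum_{|S|\le m}f_{i,S}\chi_S$ and $f_{i,S}\in\mathbb R^N$, equipped with the $L^2$ norm. Define operators on $\mathcal V_m$ by
\[
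(\mathsf af)_{i,S}=\sum_{k:\,ik\notin S}\sqrt{v_{ik}}\,C_{ik}f_{k,S\cup ik},\qquad
(\mathsf a_0f)_{i,S}=\sum_{k:\,ik\in S}(1-2p_{ik})C_{ik}f_{k,S}.
\]
Since $W_e^2=v_e+(1-2p_e)W_e$, we have $\Xi f=(\mathsf a+\mathsf a^*+\mathsf a_0)f$ for $f\in\mathcal V_{m-1}$.

The operator $\mathsf a_0$ acts on each $S$ separately. There it has at most $2m$ nonzero blocks, each of norm at most $b$. So $\|\mathsf a_0\|\le b\sqrt{2m}$.

For $\mathsf a$, apply Cauchy--Schwarz with the weights $1+\deg_S(k)$:
\[
\|(\mathsf af)_{i,S}\|^2\le\Big\|\sum_k(1+\deg_S(k))\,v_{ik}C_{ik}C_{ik}^\top\Big\|\sum_{k:\,ik\notin S}\frac{\|f_{k,S\cup ik}\|^2}{1+\deg_S(k)} .
\]
The first factor is at most $\sigma^2+mb^2/2$, because $v_{ik}\le1/4$ and $\sum_k\deg_S(k)\le2m$. Sum the second factor over $i$ and $S$. A term $\|f_{k,T}\|^2$ occurs $\deg_T(k)$ times, each time with weight $1/\deg_T(k)$. Hence $\|\mathsf a\|\le\sigma+b\sqrt{m/2}$.

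It follows that $\Xi$ maps $\mathcal V_{m-1}$ to $\mathcal V_m$ with norm at most $2\sigma+3b\sqrt m$, and it raises the degree by at most one. Applying it $m$ times to each of the $nN$ standard basis vectors gives
\[
\E\|\Xi\|^{2m}\le\E\Tr\Xi^{2m}\le nN\big(2\sigma+3b\sqrt m\big)^{2m}.\qedhere
\]
\end{proof}

\end{document}
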